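\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbf{B}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ef}{\mathsf{E}}
\newcommand{\Mf}{\mathsf{M}}
\newcommand{\TMF}{\mathrm{TMF}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\uMap}{\underline{Map}}
\DeclareMathOperator{\Spec}{Spec}
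\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gl}{gl}

\begin{document}
\title{On equivariant topological modular forms for non-abelian Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fixed points of equivariant topological modular forms for a compact Lie group $G$ depend only on the $2$-type of $BG$. For connected $G$ we identify them with the group algebra over $\TMF$ of the Pontryagin dual of $\pi_1G$. This extends the computation of Gepner and Meier from tori to all connected compact Lie groups, integrally and as $E_\infty$-rings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In this paper we compute the fixed points of equivariant topological modular forms for every connected compact Lie group. Carrying out a program of Lurie, Gepner and Meier \cite{GM} attach to each compact Lie group $G$ an $E_\infty$-ring $\TMF^{\B G}$, the $G$-equivariant $\TMF$-cohomology of a point. Their main theorem concerns the circle group $\T$ and states that $\TMF^{\B\T}\simeq\TMF\oplus\Sigma\TMF$. We show that this is the first case of a formula which involves nothing but the fundamental group.

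\subsection{Motivation and main results}
The equivariant K-theory of a point is the representation ring. For connected $G$, this is the ring of functions on the quotient of an algebraic torus by the Weyl group. In elliptic cohomology the algebraic torus becomes a power of an elliptic curve. If $G$ is simple and simply connected, the complex quotient is a weighted projective space by Looijenga's theorem \cite{Looijenga}, and its structure sheaf has the cohomology of a point. This suggests that $\TMF^{\B G}\simeq\TMF$. The difficulty lies at the torsion primes of $G$. The theory is built from all abelian subgroups of $G$, including those outside of any torus, and it contains the height $2$ Morava $E$-theory of $BG$ as a completion.

For a topological abelian group $A$, write $\TMF[A]=\TMF\otimes\Sigma^\infty_+A$. Our main computation is the following.

\begin{thm}\label{thm:A}
For every connected compact Lie group $G$ there is an equivalence
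\[\TMF^{\B G}\simeq\TMF[\Hom(\pi_1G,\T)]\]
of $E_\infty$-$\TMF$-algebras. In particular, if $\pi_1G\cong\Z^r\oplus F$ with $F$ finite, then
\[\TMF^{\B G}\simeq\bigoplus_{S\subset\{1,\dots,r\}}\Sigma^{|S|}\TMF^{\oplus|F|}.\]
\end{thm}

Thus $\TMF^{\B G}\simeq\TMF$ for all simply connected $G$, including $\mathrm{Spin}(n)$ for $n\geq3$ and $E_8$. We also get $\TMF^{\B PU(n)}\simeq\TMF[\Z/n]$, and $\TMF^{\B SO(n)}\simeq\TMF[\Z/2]$ for $n\geq 3$. For tori, the additive statement is the theorem of \cite{GM}, which we use.

Theorem \ref{thm:A} is deduced from a result about arbitrary compact Lie groups. For a space $X$, let $\langle X\rangle$ be the orbispace $\B H\mapsto\Map(BH,X)$.

\begin{thm}\label{thm:B}
For every compact Lie group $G$, the map $\B G\to\langle\tau_{\leq2}BG\rangle$ induces an equivalence
\[\TMF^{\langle\tau_{\leq2}BG\rangle}\xrightarrow{\ \simeq\ }\TMF^{\B G}.\]
In particular, a homomorphism $H\to G$ that is bijective on $\pi_0$ and $\pi_1$ induces an equivalence $\TMF^{\B G}\simeq\TMF^{\B H}$.
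\end{thm}

If $\pi_1G$ is finite, the source is Lurie's tempered cohomology of the $\pi$-finite space $\tau_{\leq2}BG$ (Lemma \ref{lem:tempered}). For disconnected groups Theorem \ref{thm:B} is a reduction rather than a closed formula; it says nothing new about finite groups.

Both theorems rest on an elliptic analogue of Atiyah's splitting principle in equivariant K-theory \cite{Atiyah}. Let $R$ be the elliptic cohomology theory of an affine scheme that is \'etale over the moduli stack of elliptic curves.

\begin{thm}\label{thm:C}
Let $G$ be a simply connected compact Lie group with maximal torus $T$. Then $R_G\to\uMap(G/T_+,R_G)$ has an $R_G$-linear retraction. Hence $R_G^*(X)\to R_T^*(X)$ is naturally split injective for all $G$-spaces $X$.
\end{thm}

\begin{cor}\label{cor:morava}
For every simply connected compact Lie group $G$ and every prime, the restriction $K(2)^*(BG)\to K(2)^*(BT)$ is injective. In particular, $K(2)^*(BG)$ is even.
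\end{cor}

\begin{cor}\label{cor:dual}
The $\TMF$-module $\TMF^{\B G}$ is dualizable for every compact Lie group $G$.
\end{cor}

Corollary \ref{cor:dual} was conjectured in \cite{GM}. It has since been announced by Gepner and Meier (see \cite{MeierAbstract} and \cite[Fact 2.10]{LTY}), and we claim no priority for it. The closest earlier work on Theorem \ref{thm:A} that we know of concerns $U(n)$, $SU(n)$ and $Sp(n)$, which have no torsion primes. Their equivariant $\TMF$ is studied by Lin and Yamashita \cite{LY}, building on forthcoming work of Gepner and Meier. For finite cyclic groups there are the computations of Chua \cite{Chua} and of Lin, Tominaga and Yamashita \cite{LTY}. We rely on the genuine equivariant refinement of Gepner, Linskens and Pol \cite{GLP} and, in the last section, on Lurie's work \cite{EllIII} on Eilenberg--MacLane spaces. Davis \cite{Davis} has extended Looijenga's theorem to families of elliptic curves using the stack of $G$-bundles; our argument uses neither version.

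\subsection{The method}
Let $W$ be the Weyl group, $E_T$ the power of the elliptic curve associated with $T$, and $D$ the sum of the kernels of the positive roots. The transfer from $T$ to $G$ takes a section $f$ of $\OO(D)$ to $\sum_{w\in W}wf$, and we need an $f$ for which this sum is $1$. On ordinary curves, Weyl's denominator formula gives local solutions, and a trace along an isogeny makes them global. What remains are finitely many supersingular points, which have codimension two in the moduli stack. We exclude them by showing that the possible sums form a locally principal ideal. This comes from a duality between the theta functions of two isogenous curves. No case distinction by root systems is needed.

\subsection{Outline of the paper}
Section \ref{sec:recoll} recalls equivariant elliptic cohomology and computes transfers. Section \ref{sec:pairs} contains the Lie theory, and Section \ref{sec:theta} constructs the section $f$, also for certain disconnected groups. We prove Theorem \ref{thm:C} and its corollaries in Section \ref{sec:split}, Theorem \ref{thm:B} in Section \ref{sec:type}, and Theorem \ref{thm:A} in Section \ref{sec:conn}.

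\subsection*{Conventions}
We use the language of $\infty$-categories and orbispaces as in \cite{GM}. Subgroups are closed, homomorphisms are continuous, and simply connected groups are connected. We write $H^\circ$ for the identity component of $H$ and $Z_N(-)$ for centralizers in $N$.

Let $\Mf$ be the moduli stack of oriented elliptic curves and $\mathcal M$ its underlying classical stack. The letter $R$ always denotes an $E_\infty$-ring with an \'etale map $\Spec R\to\Mf$. Thus $R$ is even and weakly periodic, and $R_0=\pi_0R$ is smooth of relative dimension one over $\Z$. We write $\Ef$ for the oriented curve over $R$, $E$ for its underlying curve and $e$ for the zero section. For a compact abelian Lie group $A$ with character group $\widehat A$, put $\Ef_A=\Hom(\widehat A,\Ef)$ and $E_A=\Hom(\widehat A,E)$.

\section{Equivariant elliptic cohomology and transfers}\label{sec:recoll}
This section collects the facts about equivariant elliptic cohomology that we need and derives a formula for transfers from abelian subgroups.

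The cohomology of an orbispace $X$ is
\[R^X=\lim_{\B A\to X}\Gamma(\Ef_A,\OO),\qquad \TMF^X=\lim_RR^X,\]
where $A$ runs over the compact abelian Lie groups. It depends only on the restriction of $X$ to abelian orbits, and it takes colimits to limits. Call $X'\to X$ an \emph{$R$-equivalence} if $R^X\to R^{X'}$ is an equivalence. Since colimits of presheaves are universal, this holds as soon as all pullbacks $X'\times_X\B A\to\B A$ with $A$ abelian are $R$-equivalences. We will also use that $\B$ preserves pullbacks of groups along surjections.

\begin{thm}[Gepner--Meier, Gepner--Linskens--Pol]\label{thm:input}\leavevmode
\begin{enumerate}
\item The module $\TMF^{\B\T}$ is free on $1$ and a class $\epsilon$ of degree $1$ which restricts to zero on the trivial group. The same classes form a basis of $R^{\B\T}$.
\item For every compact Lie group $H$ there is a commutative algebra $R_H$ in $\Sp^H$ representing $X\mapsto R^{[X/H]}$. Homomorphisms $q\colon H\to G$ induce compatible algebra maps $q^*R_G\to R_H$, which are equivalences if $q$ is injective.
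\item For a torus $T$ there is a symmetric monoidal left adjoint $L_T\colon\Sp^T\to\QCoh(\Ef_T)$, natural in $T$, whose right adjoint takes $\OO$ to $R_T$. It sends the dual of $T/B_+$ to $\OO_{\Ef_B}$. For a character $\alpha$, it sends $a_\alpha\colon S^0\to S^{\alpha}$ to the canonical section of $\alpha^*\OO(e)$.
\end{enumerate}
\end{thm}

Part (1) is \cite[Theorem 10.1]{GM}. Part (3) is in \cite[Section 9]{GM} for the circle and in \cite{GLP} in general. The latter paper represents $X\mapsto R^X$ by a commutative global ring spectrum for the family of abelian groups. Right induction to all compact Lie groups \cite[Section 4.5]{Schwede} gives (2).

Every compact abelian Lie group $A$ embeds into a torus, and its characters extend. So for a sum of characters $V=\bigoplus\C_\alpha$, part (3) gives isomorphisms
\begin{equation}\label{eq:thom}
\pi_*^A(R_A\otimes S^{\pm V})\cong\pi_*\Gamma\Big(\Ef_A,\bigotimes\nolimits_\alpha\alpha^*\OO(\pm e)\Big),
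\end{equation}
compatible with products and with restriction to subgroups.

\begin{lemma}\label{lem:kunneth}
If $R^X$ is dualizable, then $R^X\otimes_RR^{X'}\simeq R^{X\times X'}$ for all $X'$.
\end{lemma}
\begin{proof}
For two abelian orbits this is the K\"unneth formula for $\Ef_A\times\Ef_{A'}$. As $R^{\B A'}$ is dualizable, passing to limits gives the formula for arbitrary $X$ and $X'=\B A'$. Now pass to limits in $X'$.
\end{proof}

\begin{lemma}\label{lem:affine}
For a torus $T$, the functor $L_T$ induces an equivalence $\Mod_{R_T}(\Sp^T)\simeq\QCoh(\Ef_T)$, natural in $T$.
\end{lemma}
\begin{proof}
The $\infty$-category $\Sp^T$ is generated by compact dualizable objects, and their images are compact. Hence the right adjoint preserves colimits and satisfies the projection formula. It is conservative because the image of $L_T$ contains all powers of an ample line bundle. The claim follows from monadicity \cite[Proposition 5.29]{MNN}.
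\end{proof}

By a \emph{geometric point} we always mean a homomorphism $s\colon R_0\to k$ with $k=\overline{\F}_p$ for some prime $p$. Let $\Lambda$ be the Pontryagin dual of the torsion group $E(k)$. Then $\Lambda\cong\Lambda_1\times\Lambda_2$ with $\Lambda_2=\prod_{\ell\neq p}\Z_\ell$, where $\Lambda_1=\Lambda_2\times\Z_p$ if $s$ is ordinary and $\Lambda_1=\Lambda_2$ if $s$ is supersingular. We have
\[E_A(k)=\Hom(\Lambda,A).\]
A homomorphism $y\colon\Lambda\to H$ to a compact Lie group has finite abelian image $B$ and is a point of $E_B$. For $t\in\pi_0R^{\B H}$, let $t(y)\in k$ be the value at $y$ of the restriction of $t$ to $\pi_0R^{\B B}=\OO(E_B)$. It depends only on the conjugacy class of $y$.

\begin{lemma}\label{lem:unit}
If $t(y)\neq0$ for all $s$ and all $y\colon\Lambda\to H$, then $t$ is a unit.
\end{lemma}
\begin{proof}
For every $\B A\to\B H$ with $A$ abelian, $t$ defines a function on $E_A$ that vanishes at no closed point. So $t$ acts invertibly on $\OO_{\Ef_A}$, and hence on the limit $R^{\B H}$.
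\end{proof}

\begin{construction}\label{con:transfer}
Suppose that $H^\circ$ is semisimple and that $C\subset H$ is abelian with finite Weyl group $W_HC=N_H(C)/C$. Decompose the tangent representation $L=\mathfrak h/\mathfrak c$ as $L^{C^\circ}\oplus V$, with $V=\bigoplus_\alpha\C_\alpha$ a sum of characters that are nontrivial on $C^\circ$. Put
\[D=\sum\nolimits_\alpha\alpha^{-1}(e)\subset E_C.\]
The map $E_C\to E_{\pi_0C}$ is a trivial torsor under the abelian scheme $E_{C^\circ}$, and $D$ is a $W_HC$-invariant relative Cartier divisor. The $\alpha$ span $\mathfrak c^*$ since $\mathfrak h$ has no center, so $D$ is relatively ample. Therefore $\OO(D)$ has no higher cohomology, its sections commute with base change, and \eqref{eq:thom} identifies them with $\pi_0^C(R_C\otimes S^V)$. We define $\tr$ as the composite
\[H^0(E_C,\OO(D))\to\pi_0^C(R_C\otimes S^L)\cong\pi_0^H(R_H\otimes H/C_+)\to\pi_0R^{\B H}.\]
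In the middle is the Wirthm\"uller isomorphism \cite[Section 3.2]{Schwede}. From right to left, it is restriction to $C$ followed by the collapse $H/C_+\to S^L$.
\end{construction}

Call $z\colon\Lambda\to C$ \emph{regular} if $(H/C)^{z(\Lambda)}=W_HC$. A regular point does not lie on $D$. The following is a form of the Atiyah--Bott fixed point formula.

\begin{lemma}\label{lem:transfer}
If $z$ is regular, then $\tr(f)(z)=\sum_{w\in W_HC}f(w^{-1}z)$.
\end{lemma}
\begin{proof}
Let $B=z(\Lambda)$, and let $h^z_*(-)$ be the localization of $\pi_*^B(R_B\otimes-)$ at the maximal ideal of $\OO(E_B)$ given by $z$. This homology theory vanishes on $B/B'_+$ for $B'\subsetneq B$, because $z\notin E_{B'}$. Hence $h^z_*(H/C_+)$ is free on the fixed points $w\in W_HC$.

Let $\tilde f\in\pi_0^H(R_H\otimes H/C_+)$ be the image of $f$, and let $c_w(z)\in k$ be the residues of its coordinates in this basis. Then $\tr(f)(z)=\sum_wc_w(z)$. The collapse sends the fixed point $1$ to $0\in S^L$ and all others to the base point, so $c_1(z)=f(z)$. As $\tilde f$ is defined over $H$, it is invariant under conjugation. This gives $c_w(z)=c_1(w^{-1}z)$.
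\end{proof}

\section{Commuting pairs}\label{sec:pairs}
Our next task is to describe the homomorphisms $\Lambda\to H$ and their centralizers. Throughout this section $H$ is a compact Lie group such that $N=H^\circ$ is simply connected and $A=\pi_0H$ is abelian, and we fix a geometric point of characteristic $p$. The arguments adapt those of Borel, Friedman and Morgan \cite{BFM}. We use two classical facts.

\begin{thm}\label{thm:classical}\leavevmode
\begin{enumerate}
\item The fixed point group of an automorphism of a simply connected compact Lie group is connected \cite[Th\'eor\`eme 3.4]{Borel}.
\item Let $g\in H$ and let $T$ be a maximal torus of $Z_N(g)$. Then $\xi\mapsto g\exp\xi$ identifies the space of $N$-conjugacy classes in $gN$ with the quotient of $\mathfrak t$ by a discrete affine reflection group, and hence with a closed alcove \cite{MW,Meinrenken}.
\end{enumerate}
\end{thm}

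We also note the following. Let $T$ be a maximal torus of the centralizer in $N$ of some elements $g_i$, and let $t_i\in T$. Then $T$ is also a maximal torus of the centralizer of the $g_it_i$, since any larger torus would commute with the $t_i$.

\begin{prop}\label{prop:lifts}
Every $x\colon\Lambda\to A$ has a lift $y\colon\Lambda\to H$. If $T$ is a maximal torus of $Z_N(y)$, then every other lift is $N$-conjugate to $y\cdot y'$ for some $y'\colon\Lambda\to T$.
\end{prop}
\begin{proof}
Let $a_1,a_2\in A$ be the images of generators of $\Lambda_1,\Lambda_2$, viewed as components of $H$. Let $P\subset a_1\times a_2$ be the space of commuting pairs. We first show that $P$ is nonempty and connected.

Let $\Delta$ be the space of $N$-conjugacy classes in $a_1$, and let $gT\subset a_1$ be a coset as in Theorem \ref{thm:classical}(2). By that theorem and the preceding observation, all such cosets are $N$-conjugate. So some element of $a_2$ normalizes $gT$. Its action lifts to an affine automorphism of $\mathfrak t$ normalizing the reflection group, and the lift can be chosen to preserve a given alcove. Thus $a_2$ acts affinely on the compact convex set $\Delta$, and $\Delta^{a_2}$ is nonempty and convex. The first projection $P\to\Delta^{a_2}$ is surjective. If the class of $g_1$ is fixed, the elements of $a_2$ commuting with $g_1$ form a coset of the connected group $Z_N(g_1)$. Hence the fibers are connected, and so is the compact space $P$.

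For $g=(g_1,g_2)\in P$ choose a maximal torus $T_g$ of $Z_N(g_1,g_2)$. Let $[g]$ be the set of $N$-conjugates of the pairs $(g_1t_1,g_2t_2)$ with $t_i\in T_g$. These sets are closed, and by the observation they partition $P$. To see that there are only finitely many, embed $H$ into a unitary group. Each commuting pair fixes a flag. The isotropy groups $B$ of $H$ on the flag manifold are abelian and fall into finitely many $N$-conjugacy classes, and two pairs in the same component of $B\times B$ define the same set. As $P$ is connected, we conclude that $P=[g]$ for every $g$.

Take any $(g_1,g_2)\in P$. After multiplying by elements of the identity component of the closed subgroup they generate, both have finite order. Replacing $g_i$ by its prime-to-$p$ part whenever $\Lambda_i$ has no factor $\Z_p$ gives a lift $y$. The second claim follows from $P=[g]$, applied to the pair defined by $y$.
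\end{proof}

\begin{lemma}\label{lem:torsion}
Let $y\colon\Lambda\to H$ and $Z=Z_N(y)$. Then $|\pi_0Z|$ is prime to $p$. In the supersingular case, $\pi_1Z$ has no $p$-torsion.
\end{lemma}
\begin{proof}
Let $\gamma$ be an automorphism of order $m$ of a connected compact Lie group $K$. The universal cover $\widetilde K$ is the product of a vector space and a simply connected compact group, so $\widetilde K^\gamma$ is connected. The exact sequence $\widetilde K^\gamma\to K^\gamma\to H^1(\Z/m;\pi_1K)$ shows that $m$ kills $\pi_0K^\gamma$. Applying this to $K=Z_N(g_1)$, we find that $|\pi_0Z_N(g_1,g_2)|$ is prime to $p$ whenever $g_1,g_2$ commute and $g_2$ has finite order prime to $p$. This proves the first claim.

In the supersingular case the image of $y$ is generated by elements $g_1,g_2$ of order prime to $p$. Suppose $c\in\pi_1Z$ has order $p$. Then $c$ is a central element of the simply connected cover $Z'$ of $[Z^\circ,Z^\circ]$. For a Coxeter element $w$, the endomorphism $w-1$ of a maximal torus of $Z'$ is an isogeny. Hence $c$ is the commutator of a lift of $w$ with an element $\tilde g$ of $p$-power order. Let $g\in Z^\circ$ be the image of $\tilde g$. Taking commutators with $\tilde g$ defines a homomorphism $\pi_0Z_{Z^\circ}(g)\to\pi_1Z$ whose image contains $c$. But $Z_{Z^\circ}(g)$ is an open subgroup of $Z_N(g_1,g_2,g)=Z_N(g_1g,g_2)$, whose number of components is prime to $p$. This is a contradiction.
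\end{proof}

\begin{construction}\label{con:Y}
Let $x\colon\Lambda\to A$ be surjective. Choose $y$ and $T$ as in Proposition \ref{prop:lifts} and put $C=y(\Lambda)T$. Then $N_H(C)^\circ=Z_N(C)^\circ=T$, so Construction \ref{con:transfer} applies. Let
\[Y=y+E_{T,k}\subset E_{C,k},\]
and let $W\subset W_HC$ be the stabilizer of $Y$. We record four properties.
\begin{enumerate}
\item The kernel $\pi_0(C\cap N)$ of $\pi_0C\to A$ has order prime to $p$. Indeed, it embeds into $\pi_0Z_N(y)$, because $T$ is its own centralizer in $Z_N(y)^\circ$.
\item For $z\in Y(k)$ we have $C=z(\Lambda)T$, and $T$ is a maximal torus of $Z=Z_N(z)$. Since $H=NC$, the stabilizer of $z$ is $W_z=N_Z(T)/(C\cap N)$. By Lemma \ref{lem:torsion}, it contains the Weyl group of $Z^\circ$ with index prime to $p$.
\item The characters $\pm\alpha$ with $\alpha(z)=e$ restrict on $T$ to the roots of $Z^\circ$, each occurring once.
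\item $Y$ has regular points. Indeed, there are finitely many proper isotropy groups $C'$ of $C$ on $H/C$. None of the $E_{C'}$ contains the irreducible variety $Y$, since the images of the $z\in Y(k)$ generate a dense subgroup of $C$.
\end{enumerate}
\end{construction}

\section{Theta functions of trace one}\label{sec:theta}
This section is purely algebro-geometric. For a finite group $W$, write $J=\sum_{w\in W}w$. We want to solve the equation $Jf=1$ in $H^0(Y,\OO(D))$.

First let $Z$ be any connected compact Lie group, with maximal torus $T$ and Weyl group $W$. On $E_T$ we have the root divisor $D=\sum_{\alpha>0}D_\alpha$ with $D_\alpha=\alpha^{-1}(e)$. We view sections of $\OO(D)$ as rational functions and let $W$ act accordingly.

\begin{lemma}\label{lem:regular}
Over a regular base, a reflection $s_\alpha$ fixes $D_\alpha$ and acts by $-1$ on $\OO(D)|_{D_\alpha}$. If $g$ is a section of $\OO(D)$ on $E_T$, or on its completion at the origin, then $Jg$ is a regular function.
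\end{lemma}
\begin{proof}
We may assume that $\alpha$ is simple. The formula $s_\alpha z=z-\alpha^\vee(\alpha(z))$ shows that $s_\alpha$ is the identity on $D_\alpha$. It permutes the positive roots $\beta\neq\alpha$, and $s_\alpha\beta=\beta$ on $D_\alpha$. So it acts trivially on the restriction of $\bigotimes_{\beta\neq\alpha}\beta^*\OO(e)$. On the remaining factor it acts as $[-1]$ does on $\OO(e)|_e$, namely by $-1$.

As $Jg$ lies in the image of $1+s_\alpha$, it is a section of $\OO(D-D_\alpha)$ for every $\alpha$. Different $D_\alpha$ have no common component, so $Jg$ has no poles.
\end{proof}

We say that $Z$ \emph{has a local solution} at a geometric point if $Jg=1$ for some section $g$ of $\OO(D)$ on the completion of $E_{T,k}$ at the origin. At an ordinary point every $Z$ has a local solution. There the formal group of $E_k$ is multiplicative, and Weyl's denominator formula says that
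\begin{equation}\label{eq:weyl}
J\Big(\prod\nolimits_{\alpha>0}(1-e^{-\alpha})^{-1}\Big)=1.
\end{equation}

The next lemma passes from local to global solutions. Its use of an endomorphism of degree prime to $p$ is familiar from vanishing theorems; compare \cite{KT}.

\begin{lemma}\label{lem:global}
In the situation of Construction \ref{con:Y}, suppose that $Z_N(z)^\circ$ has a local solution for every $z\in Y(k)$. Then $Jf=1$ for some $f\in H^0(Y,\OO(D))$.
\end{lemma}
\begin{proof}
Let $\pi\colon Y\to Y/W$ be the quotient. Let $\mathcal K$ and $\mathcal I$ be the kernel and the image of the $\OO_{Y/W}$-linear endomorphism $J$ of $\pi_*\OO(D)$. We claim that $1$ is a section of $\mathcal I$. This can be checked after completion at a point $\pi(z)$, where $\pi_*\OO(D)$ becomes a sum over the orbit of $z$. Translate a local solution for $Z_N(z)^\circ$ to $z$, divide it by the index of the Weyl group of $Z_N(z)^\circ$ in $W_z$, and take zero at the other points of the orbit. By properties (2) and (3) this is a preimage of $1$.

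Taking norms of local equations gives a Cartier divisor $D'$ on $Y/W$ with $\pi^*D'=|W|D$, and $D'$ is ample. Choose an integer $\ell\equiv1$ modulo $2p\,|W|\,|\pi_0C|$ so large that $H^1(Y/W,\mathcal K(mD'))=0$ for $m=(\ell^2-1)/|W|$. Multiplication by $\ell$ on $E_C$ restricts to a $W$-equivariant finite \'etale map $[\ell]\colon Y\to Y$ of degree prime to $p$.

Let $\psi_\ell$ be the $\ell$-th division polynomial, an even function on $E_k$ with divisor $E[\ell]-\ell^2e$. The function $\psi=\prod_\alpha\psi_\ell\circ\alpha$ on $Y$ is $W$-invariant, and
\[\operatorname{div}\psi=[\ell]^*D-\ell^2D\geq-(\ell^2-1)D.\]
Hence $\psi$ is a section of $\OO(mD')$, and so of $\mathcal I(mD')$. By the choice of $\ell$, we have $\psi=Jg$ for some $g\in H^0(Y,\OO(\ell^2D))$. Then $g/\psi$ is a section of $\OO([\ell]^*D)$ with $J(g/\psi)=1$. Let $f$ be its trace along $[\ell]$, divided by $\deg[\ell]$.
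\end{proof}

To treat supersingular points we need the algebraic Stone--von Neumann theorem \cite[Chapters V and VI]{MB}. Let $\mathcal L$ be an ample line bundle on an abelian scheme over a noetherian local ring, and let $V=H^0(\mathcal L)$ have rank $n$. The theta group $\Theta$ of automorphisms of $\mathcal L$ covering translations is a central extension by $\Gm$ of a finite flat group scheme $K(\mathcal L)$ of order $n^2$. For every representation $U$ of $\Theta$ on which $\Gm$ acts with weight one, the evaluation $V\otimes\Hom_\Theta(V,U)\to U$ is an isomorphism. As in Zarhin's trick, we will use an isogeny of degree $-1$ modulo $n$ to invert the commutator pairing.

\begin{thm}\label{thm:theta}
Let $G$ be simply connected with maximal torus $T$. Then there is a section $f\in H^0(E_T,\OO(D))$, defined over $R_0$, with $Jf=1$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:regular}, the image of $J$ on $H^0(E_T,\OO(D))$ is an ideal $I\subset R_0$. It contains $J(1)=|W|$. By \eqref{eq:weyl} and Lemma \ref{lem:global}, applied with $H=G$ and $y$ trivial, it does not vanish at any ordinary closed point. So its zero set consists of finitely many supersingular closed points. Suppose there is one, and let $O$ be the strict henselization of $R_0$ there. This is a regular local ring of dimension two. We will show that $IO$ is principal, which contradicts Krull's principal ideal theorem.

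We work over $O$ and put $\mathcal L=\OO(D)$, with $V$, $n$ and $\Theta$ as above. Choose $d>0$ with $d\equiv-1$ modulo $2pn$, and let $\phi\colon E\to E'$ be the quotient by a cyclic \'etale subgroup of order $d$. Define $\mathcal L'$ and $V'$ like $\mathcal L$ and $V$, using $E'$. Since $d$ is odd, the divisor $\ker\phi$ is linearly equivalent to $d\cdot e$. So the induced isogeny $\phi_T\colon E_T\to E'_T$ satisfies $\phi_T^*\mathcal L'\cong\mathcal L^d$. Comparing Euler characteristics shows that $V'$ has rank $n$.

The group $\Theta$ acts on $\mathcal L^d$ by $d$-th tensor powers. This action commutes with that of $\ker\phi_T$, because the commutator is a pairing $K(\mathcal L)\times\ker\phi_T\to\Gm$ of group schemes of coprime orders. Therefore $V'=H^0(\mathcal L^d)^{\ker\phi_T}$ is a representation of $\Theta$ of weight $d$. The $W$-actions on $\phi_T^*\mathcal L'$ and $\mathcal L^d$ agree up to scalars, so both $V$ and $V'$ are representations of $\Theta\rtimes W$. Now
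\[U=(V')^*\otimes(\det V)^{\otimes(d+1)/n}\]
has weight one and rank $n$. Thus $\Hom_\Theta(V,U)$ is free of rank one, and we obtain an isomorphism of $O[W]$-modules
\[V^*\cong V'\otimes\chi\]
for some character $\chi\colon W\to O^\times$.

We claim that $\chi$ is trivial. Embed $O$ into $\C$ and consider a reflection $s_\alpha$. As $G$ is simply connected, the cocharacter $\alpha^\vee$ is primitive, so the fixed locus of $s_\alpha$ is exactly $D_\alpha$. This is a disjoint union of translates of an abelian subvariety, and its normal bundle is trivial. The reflection acts by $-1$ on the normal bundle and, by Lemma \ref{lem:regular}, on $\mathcal L|_{D_\alpha}$. The holomorphic Lefschetz formula gives
\[\operatorname{trace}(s_\alpha\mid V)=-\tfrac12\dim H^0(D_\alpha,\mathcal L|_{D_\alpha})<0.\]
The same holds for $V'$. Hence the sign $\chi(s_\alpha)$ is $+1$, which proves the claim.

The constant function $1\in V'$ is nonzero modulo the maximal ideal, so it is part of a basis. If $v\in V'$ is invariant, then $|W|v=Jv$ is constant, and hence so is $v$. Thus $(V^*)^W\cong(V')^W$ is generated by a surjective linear form $\lambda\colon V\to O$. The form $J\colon V\to O$ is invariant, so $J=c\lambda$ for some $c\in O$, and $IO=(c)$.
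\end{proof}

\begin{cor}\label{cor:theta}
In the situation of Construction \ref{con:Y} there is always an $f\in H^0(Y,\OO(D))$ with $Jf=1$.
\end{cor}
\begin{proof}
By \eqref{eq:weyl} and Lemmas \ref{lem:torsion} and \ref{lem:global}, it suffices to find a local solution for a connected group $Z$ such that $\pi_1Z$ has no $p$-torsion. Let $T'\to T$ be the map of maximal tori induced by the simply connected cover of $[Z,Z]$. On cocharacters it is injective with cokernel $\pi_1Z$, and hence split injective after tensoring with $\Z_p$. So $E_{T',k}\to E_{T,k}$ is a closed immersion on completions at the origin, compatible with $W$ and $D$. Extend the section from Theorem \ref{thm:theta} to a formal section $g$ on $E_{T,k}$. By Lemma \ref{lem:regular}, $Jg$ is an invariant regular function, and its value at the origin is $1$. Then $g/Jg$ is a local solution.
\end{proof}

\section{The splitting principle and finiteness}\label{sec:split}
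We now return to topology and draw the first consequences of Theorem \ref{thm:theta}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $f$ be as in Theorem \ref{thm:theta} and put $t=\tr(f)$. Fix a geometric point. By Lemma \ref{lem:transfer} we have $t(z)=1$ for all regular $z\in E_T(k)$. As functions on $E_{T,k}$ are constant, this holds for all $z$. Every $\Lambda\to G$ is conjugate into $T$ by Proposition \ref{prop:lifts}, so $t$ is a unit by Lemma \ref{lem:unit}. By construction, $t$ lifts to $\pi_0^G(R_G\otimes G/T_+)$. Hence $R_G\otimes G/T_+\to R_G$ has an $R_G$-linear section, and its dual is the required retraction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:morava}]
Evaluating on $EG$ gives an $R$-linear retraction of $R^{BG}\to R^{BT}$. Choose $R$ such that $R_0$ has a supersingular maximal ideal generated by a regular sequence $(p,v)$. We obtain a retraction for $R/(p,v)$, which is a sum of shifts of $K(2)$.
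\end{proof}

For a homomorphism $q\colon H\to G$, let $q_*\colon\Sp^H\to\Sp^G$ be the right adjoint of $q^*$.

\begin{prop}\label{prop:finite}
Let $H$ be any compact Lie group.
\begin{enumerate}
\item For every homomorphism $q\colon H\to T$ to a torus, $q_*R_H$ is a compact $R_T$-module. In particular, $R^{\B H}$ is a compact $R$-module.
\item The assignment $R\mapsto R^{\B H}$ is a quasi-coherent sheaf on $\Mf$.
\item For a geometric point $R_0\to k$, every $R_0$-algebra map $\pi_0R^{\B H}\to k$ is evaluation at some $y\colon\Lambda\to H$.
\end{enumerate}
\end{prop}
\begin{proof}
Embed $H$ into some $SU(m)$ and let $X$ be the flag manifold. It is a finite $H$-complex with abelian isotropy groups. By Theorem \ref{thm:C}, the unit $R_H\to\uMap(X_+,R_H)$ has an $R_H$-linear retraction.

For (1) we may therefore assume that $H$ is abelian. Factor $q$ as an embedding into a torus $T'$ followed by a projection $T'\to T$. The pushforward of $R_H$ to $T'$ is the compact module $\uMap(T'/H_+,R_{T'})$. Under Lemma \ref{lem:affine}, the further pushforward to $T$ is the direct image along the smooth proper map $\Ef_{T'}\to\Ef_T$, which preserves perfect sheaves.

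The retraction splits the Amitsur complex of $\uMap(X_+,R_H)$. Hence $\pi_*R^{\B H}$ is the equalizer of $\pi_*R^{[X/H]}\rightrightarrows\pi_*R^{[X^2/H]}$. These two terms commute with \'etale base change in $R$, by induction over the cells. This proves (2).

For (3), consider the map $\pi_0R^{\B H}\to\prod_BH^0(E_B,\OO)$, where the $H/B$ are the orbit types of $X$. An element of its kernel is nilpotent in each $\pi_0R^{\B B}$. It is then nilpotent in $\pi_0R^{[X/H]}$, and hence in $\pi_0R^{\B H}$. The target is finite over $R_0$, so every map to $k$ extends over it. Finally, $E_B\to\Spec H^0(E_B,\OO)$ is surjective since $E_B$ is proper.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dual}]
By Proposition \ref{prop:finite}, $R\mapsto R^{\B G}$ is a dualizable object of $\QCoh(\Mf)$. The global sections functor $\QCoh(\Mf)\to\Mod_{\TMF}$ is a symmetric monoidal equivalence \cite{MM}.
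\end{proof}

\section{Fixed points depend only on the $2$-type}\label{sec:type}
In this section we prove Theorem \ref{thm:B}. The main step shows that simply connected normal subgroups are invisible to elliptic cohomology.

\begin{prop}\label{prop:inflation}
Let $1\to N\to H\to A\to1$ be an extension of compact Lie groups with $N$ simply connected and $A$ abelian. Then $\B H\to\B A$ is an $R$-equivalence.
\end{prop}
\begin{proof}
\emph{Step 1.} Assume that $A$ is finite, and let $x\in E_A(k)$ be a surjective homomorphism $\Lambda\to A$. Let $O$ be the strict henselization of $\OO(E_A)$ at $x$, and put $M_*=\pi_*R^{\B H}\otimes_{\OO(E_A)}O$. We show that the unit $O\otimes_{R_0}\pi_*R\to M_*$ is bijective.

We use the notation of Construction \ref{con:Y}. By property (1), the map $E_{\pi_0C}\to E_A$ is finite \'etale near $x$. So $E_C\times_{E_A}\Spec O$ is a disjoint union of copies of $E_{T,O}$. Let $\mathcal Y$ be the one with special fiber $Y$, and let $Q_*$ be the corresponding factor of $\pi_*R^{\B C}\otimes_{\OO(E_A)}O$. Lift the section from Corollary \ref{cor:theta} to $\mathcal Y$ and extend it by zero to the other components. Call the result $f$, and put $t=\tr(f)\in M_0$.

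Lemma \ref{lem:transfer} gives $t(z)=1$ for regular $z\in Y(k)$, and hence for all $z\in Y(k)$. By Proposition \ref{prop:finite}, $M_0$ is a finite $O$-algebra whose maximal ideals come from lifts of $x$. All lifts are conjugate into $Y(k)$ by Proposition \ref{prop:lifts}. So $t$ is a unit. The reciprocity formula $t\cdot m=\tr(f\cdot\res m)$ now shows that restriction $M_*\to Q_*$ is injective. Its image consists of $W$-invariants.

The descent spectral sequence for $\Ef_C\simeq\Ef_{\pi_0C}\times\Ef_T$ degenerates by the K\"unneth formula. Thus $Q_*$ has a finite $W$-stable filtration whose quotients are, up to shifts,
\[H^i(\mathcal Y,\OO)\otimes_{R_0}\pi_*R\cong\big({\textstyle\bigwedge^i}\widehat T\big)\otimes_\Z H^1(E_O,\OO)^{\otimes i}\otimes_{R_0}\pi_*R.\]
Here $W$ acts through $\widehat T$, because translations act trivially on cohomology.

We claim that there are no invariants for $i>0$. As $O$ is flat over $\Z$, it suffices to check this for $\bigwedge^i\mathfrak t^*$. Each $\alpha\colon Y\to E_k$ is surjective, so it vanishes at some $z$. By properties (2) and (3), $W$ contains an element that acts on $\mathfrak t$ as the orthogonal reflection in $\ker\alpha$. An invariant alternating form is killed by contraction with the normal vectors of these hyperplanes. These vectors span $\mathfrak t$, which proves the claim.

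It follows that $M_*\to H^0(\mathcal Y,\OO)\otimes_{R_0}\pi_*R=O\otimes_{R_0}\pi_*R$ is injective. It is also left inverse to the unit, so the unit is bijective.

\emph{Step 2.} We prove the proposition first for finite $A$, by induction on the order, and then for all $A$. So we may assume that it holds over every proper finite subgroup of $A$. Choose an embedding $i\colon A\to T'$ into a torus, and let $q\colon H\to T'$ be the composite. Let $F$ be the cofiber of $i_*R_A\to q_*R_H$. By Lemma \ref{lem:affine} and Proposition \ref{prop:finite}, it corresponds to a perfect sheaf $\mathcal F$ on $\Ef_{T'}$, which is a module over $\OO_{\Ef_A}$. It suffices to show that its stalk vanishes at every $x\in E_A(k)$.

Let $B=x(\Lambda)$. If $B=A$, then $\Ef_A$ is affine and Step 1 applies. Otherwise, let $B'\subset B$. The $B'$-fixed points of $F$ are the cofiber of
\[R^{[(T'/B')/A]}\to R^{[(T'/B')/H]}.\]
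This cofiber vanishes by induction, as $T'/B'$ is a finite $A$-complex all of whose isotropy groups are $B'$. Hence the restriction of $F$ to $B$ is zero, which means that $\mathcal F\otimes\OO_{\Ef_B}=0$. The subscheme $\Ef_B$ is the kernel of the isogeny $\Ef_{T'}\to\Ef_{T'/B}$. So near $x$, the sheaf $\OO_{\Ef_B}$ is a Koszul complex on functions vanishing at $x$. The homotopy sheaves of $\mathcal F$ are coherent, and Nakayama's lemma gives $\mathcal F_x=0$.
\end{proof}

We need two facts about classifying spaces. The first is a theorem of Rezk \cite{Rezk}: if $Q^\circ$ is a torus, then $\B Q\to\langle BQ\rangle$ is an equivalence. For the second, let $K$ be a compact Lie group and $F$ a finite abelian group. Then every fibration over $BK$ with fiber $BF$ comes from an extension of Lie groups $1\to F\to H\to K\to1$. Indeed, for a fixed action of $\pi_0K$ on $F$, both are classified by $H^2(BK;F)$; see \cite{Wigner}.

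\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $X=\tau_{\leq2}BG$. We show that $\B G\to\langle X\rangle$ is an $R$-equivalence for every $R$. By Proposition \ref{prop:inflation} it suffices to prove the following. For abelian $A$ and any map $BA\to X$, the pullback $P=\B A\times_{\langle X\rangle}\B G$ agrees on abelian orbits with $\B H$, where $H$ is an extension of $A$ by a simply connected group.

Let $G'=[G^\circ,G^\circ]$, $F=\pi_1G'$ and $Q=G/G'$. Then $F$ is finite, $Q^\circ$ is a torus, and $X\to BQ$ has fiber $K(F,2)$. By Rezk's theorem, the composite $BA\to BQ$ is induced by a homomorphism. Put $K=A\times_QG$. The map
\[BA\times_XBG\to BA\times_{BQ}BG\simeq BK\]
is a pullback of the diagonal $X\to X\times_{BQ}X$, so its fiber is $BF$. It is therefore of the form $BH\to BK$ for an extension $H$ of $K$ by $F$. The fiber of $BH\to BA$ is that of $BG\to X$, which is $2$-connected. So $H\to A$ is surjective with simply connected kernel.

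As $\langle-\rangle$ preserves limits and $\B K\simeq\B A\times_{\langle BQ\rangle}\B G$, we have $P\simeq\B K\times_{\langle BK\rangle}\langle BH\rangle$. This yields a map $\B H\to P$ over $\B K$. Pull it back along a homomorphism $A'\to K$ with $A'$ abelian, and put $H'=A'\times_KH$. We obtain the map
\[\B H'\to\B A'\times_{\langle BA'\rangle}\langle BH'\rangle.\]
The identity components of $A'$ and $H'$ are tori, so this is an equivalence by Rezk's theorem.
\end{proof}

\section{The fixed points for connected groups}\label{sec:conn}
For connected $G$ we have $\tau_{\leq2}BG=K(\pi_1G,2)$. It remains to compute the $E_\infty$-rings attached to $\K_n=\langle K(\Z/n,2)\rangle$ and to $\B\T\simeq\langle K(\Z,2)\rangle$.

On finite abelian groups, $\B A\mapsto R^{\B A}$ is the functor which Lurie associates with the oriented $\mathbf P$-divisible group of torsion points of $\Ef$ \cite[Sections 2.9 and 3.5]{EllIII}. His \emph{tempered cohomology} of a space $X$ is $\lim_{BA\to X}R^{\B A}$, with $A$ running over finite abelian groups only.

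\begin{lemma}\label{lem:tempered}
If $X$ is a connected $2$-type with finite homotopy groups, then $R^{\langle X\rangle}$ is the tempered cohomology of $X$.
\end{lemma}
\begin{proof}
Consider the presheaf $P(\B A)=\Map(B\pi_0A,X)$ on abelian orbits. It is left Kan extended from finite abelian groups, so $R^P$ is the tempered cohomology of $X$. The map $P\to\langle X\rangle$ is the inclusion of those components $BA\to X$ that vanish on $\pi_2$. For any $\B A\to\langle X\rangle$, the pullback $P_A\subset\B A$ therefore contains some isogeny $A'\to A$.

Let $U_\bullet$ be the \v{C}ech nerve of $\B A'\to\B A$. For every $Z\to\B A$ we have $R^Z\simeq\operatorname{Tot}R^{Z\times_{\B A}U_\bullet}$. For abelian orbits this is descent along a base change of the faithfully flat map $\Ef_{A'}\to\Ef_A$, and the general case follows by taking limits. The right-hand side is the same for $Z=P_A$ and $Z=\B A$. So $P\to\langle X\rangle$ is an $R$-equivalence.
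\end{proof}

Extending the theorem of Ravenel and Wilson, Lurie shows that the tempered cohomology of $K(\Z/p^a,d)$ is a finitely generated projective module of rank $p^{a\binom hd}$, where $h$ is the height of the $p$-divisible group \cite[Section 4.4]{EllIII}. For us $h=d=2$. The following refinement is modelled on the corresponding result of Hopkins and Lurie for Lubin--Tate spectra \cite{HL}.

\begin{prop}\label{prop:cyclic}
For $n=p^a$ there is an equivalence $R^{\K_n}\simeq R[\Z/n]$ of augmented $E_\infty$-$R$-algebras, natural in $R$. The inclusion $\Z/p^a\to\Z/p^{a+1}$ of coefficients induces the projection $R[\Z/p^{a+1}]\to R[\Z/p^a]$.
\end{prop}
\begin{proof}
We have $R^{\K_n}\simeq R^{\B PU(n)}$ by the proof of Theorem \ref{thm:B}. By Proposition \ref{prop:finite} and Lurie's theorem, $R\mapsto R^{\K_n}$ is thus a locally free sheaf $\mathcal A$ of rank $n$ on $\Mf$. The addition on $\K_n$ and Lemma \ref{lem:kunneth} make it a commutative and cocommutative Hopf algebra in the $E_\infty$-sense. Hence $\mathcal G=\Spec\pi_0\mathcal A$ is a finite flat commutative group scheme of order $n$ over $\mathcal M$. We claim that $\mathcal G\cong\mu_n$.

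Fix a geometric point with values in $k$. A class in the continuous cohomology $H^2(\Lambda;\Z/n)$ comes from a finite quotient $B$ of $\Lambda$. It gives a map $\B B\to\K_n$, and so a point of $\mathcal G$. The resulting homomorphism
\[H^2(\Lambda;\Z/n)\to\mathcal G(k)\]
is surjective by Proposition \ref{prop:finite}(3) for $PU(n)$. If $k$ has characteristic $p$, the source is zero. As closed points are dense, all fibers of $\mathcal G$ in characteristic $p$ are therefore connected. In other characteristics the source is $\bigwedge^2E[n](k)$, and both sides have order $n$. So over $\mathcal M[1/p]$, the pairing $E[n]\times E[n]\to\mathcal G$ given by the cup product induces $\bigwedge^2E[n]\cong\mathcal G$. The Weil pairing identifies this group with $\mu_n$, in such a way that the inclusion of coefficients corresponds to $\mu_{p^a}\subset\mu_{p^{a+1}}$.

Now pass to the completion of $R_0$ at a minimal prime over $p$, a discrete valuation ring with uniformizer $p$. The closures of the subgroups $\mu_{p^i}$ filter $\mathcal G$ by group schemes of order $p$ with connected special fiber. By Tate and Oort \cite{TO}, a group scheme of order $p$ is given by parameters $b,b'$ with $bb'$ a unit multiple of $p$. It is \'etale if and only if $b$ is a unit, and its Cartier dual is \'etale if and only if $b'$ is a unit. In our case $b$ is not a unit, so $b'$ is. Thus the Cartier dual $\mathcal G^\vee$ is \'etale in codimension one. Its discriminant is then invertible, so it is \'etale everywhere. It is constant over $\mathcal M[1/p]$, and hence over the normal stack $\mathcal M$. This proves the claim.

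The dual $\mathcal A^\vee$ is again a commutative and cocommutative bialgebra \cite[Section 3]{EllI}, and we have shown that it is \'etale as an algebra. The functor $\pi_0$ is an equivalence on \'etale algebras \cite[Theorem 7.5.0.6]{HA}. So $\mathcal A^\vee$ is equivalent as a bialgebra to the functions on $\Z/n$, compatibly in $a$. Dualizing gives $\mathcal A\simeq\OO_\Mf[\Z/n]$.
\end{proof}

\begin{prop}\label{prop:circle}
There is an equivalence $\TMF[\T]\simeq\TMF^{\B\T}$ of $E_\infty$-$\TMF$-algebras.
\end{prop}
\begin{proof}
An algebra map $\TMF[\T]\to\TMF^{\B\T}$ is the same as a map of spectra $\Sigma\Z\to\gl_1\TMF^{\B\T}$, and it is an equivalence if the generator goes to $\epsilon$. We first construct such a map after completion at a prime $p$, which we indicate by a subscript. Recall that $\pi_0\TMF=\Z[j]$ and that the torsion in $\pi_*\TMF$ is bounded \cite{BR}. Thus $\pi_0\TMF_p=\Z[j]^\wedge_p$.

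\emph{Step 1.} For $n=p^a$, let $P_n$ be the quotient of $\B\T$ by the group object $\B\T$, acting through multiplication by $n$. Then $P_n\to\K_n$ is the inclusion of those components $BA\to K(\Z/n,2)$ whose integral Bockstein vanishes. We claim that $R_p^{\K_n}\simeq R_p^{P_n}$.

For abelian $A$, the group $H^3(BA;\Z)$ consists of the alternating $\T$-valued pairings on $\pi_0A$. So the pullback of $P_n$ to $\B A$ is $[E\mathcal F/A]$, where $\mathcal F$ is the family of isotropic subgroups of a pairing of $p$-power order. By Lemma \ref{lem:kunneth} we may assume that $A$ is finite. Let $B\subset A$ be a subgroup that is not in $\mathcal F$. Its Sylow $p$-subgroup is not cyclic, so in characteristic $p$ no $\Lambda\to B$ is surjective. Hence the locus $p=0$ in $E_B$ is covered by the $E_{\ker\alpha}$ for the nontrivial characters $\alpha$ of $B$.

By \eqref{eq:thom} we can write $1=\sum b_ic_i$ with $b_i\in\pi_0^B(R_B\otimes S^{-\alpha})$ and $c_i\in\pi_0^B(R_B\otimes S^\alpha)$. The functions $a_\alpha b_i$ vanish on $E_{\ker\alpha}$. They generate the unit ideal in the geometric fixed points $\pi_0\Phi^BR_B$, where $a_\alpha$ is invertible. It follows that $p$ is invertible in $\Phi^BR_B$. So $p$ is invertible in the ring $\widetilde E\mathcal F\otimes R_A$, and hence on its module $\uMap(\widetilde E\mathcal F,R_A)$. This proves the claim.

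\emph{Step 2.} Let $\X$ be the bar construction on $\B\T$. The colimit of the $P_{p^a}$ is the quotient by $\B\T$ of the mapping telescope of $p\colon\B\T\to\B\T$. As $p^*\epsilon=p\epsilon$ in $\pi_1R^{\B\T}$, the telescope has the $R_p$-cohomology of a point. By Lemma \ref{lem:kunneth}, Step 1 and Proposition \ref{prop:cyclic}, we obtain
\[R_p^{\X}\simeq\lim\nolimits_aR_p^{P_{p^a}}\simeq\lim\nolimits_aR_p[\Z/p^a],\]
naturally in $R$ and hence also for $\TMF$. Writing $u$ for the generator of $\Z_p=\lim\Z/p^a$, we have $\pi_0R_p^\X=(\pi_0R_p)[[u-1]]$.

Let $\sigma$ be the map on reduced cohomology induced by $\Sigma\B\T\to\X$. Write $\sigma(u-1)=\kappa\epsilon$ with $\kappa\in\Z[j]^\wedge_p$. The $E_2$-page of the spectral sequence for $R_p^\X=\operatorname{Tot}R_p^{\B\T^\bullet}$ is the cohomology of an exterior coalgebra on $\epsilon$. It is polynomial on a class of total degree zero, so the spectral sequence collapses and $\sigma$ is surjective for $R_p$. As $\sigma$ kills products, $\kappa$ is a unit in every $\pi_0R_p$.

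\emph{Step 3.} We show that $\kappa$ is constant. Serre duality gives $\pi_1R^{\B\T}\cong H^1(E,\Omega^1)\cong R_0$. Under this isomorphism $\epsilon$ is a global unit on $\mathcal M$, and hence equal to $\pm1$. Let $d\neq p$ be a prime that is invertible in $R$, and let $\phi\colon\Ef\to\Ef'$ be the quotient by an \'etale subgroup of order $d$. As $\phi$ is an equivalence on formal groups, $\Ef'$ inherits an orientation. It has classes $\epsilon'$ and $u'$, pulled back from $\Mf$, and $\phi$ induces a natural transformation $\phi^*$ of cohomology theories.

We have $\phi^*\epsilon'=d\epsilon$, because $\phi$ has degree $d$. We have $\phi^*u'=u^d$, because $\phi$ raises the Weil pairing to the $d$-th power. Applying $\sigma$ gives $\kappa(j(E'))=\kappa(j(E))$. Now take a curve with good reduction and without complex multiplication over a finite extension of $\mathbb Q_p$. Iterated $d$-isogenies produce infinitely many integral $j$-invariants at which $\kappa$ takes the same value. By Weierstrass preparation $\kappa$ is constant, so $\kappa\in\Z_p^\times$.

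\emph{Step 4.} The element $\kappa^{-1}\in\lim\Z/p^a$ defines a map of spectra $\Z\to\gl_1\TMF_p^\X$ that is trivialized at the base point. Restricting along $\Sigma\B\T\to\X$ gives a map $\Sigma\Z\to\gl_1\TMF_p^{\B\T}$, which sends the generator to $\sigma(u^{1/\kappa}-1)=\epsilon$.

For a rational $E_\infty$-ring $S$, homotopy classes of maps $\Sigma\Z\to\gl_1S$ correspond bijectively to elements of $\pi_1S$. So the maps for all $p$ and the rational class $\epsilon$ glue along the arithmetic square of $\TMF^{\B\T}$. We obtain an algebra map $\TMF[\T]\to\TMF^{\B\T}$ that is an equivalence rationally and after each completion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $\pi_1G\cong\Z^r\oplus\bigoplus_i\Z/n_i$ with prime powers $n_i$. By Theorem \ref{thm:B}, we may replace $\B G$ by $(\B\T)^r\times\prod_i\K_{n_i}$. By Lemma \ref{lem:kunneth}, the sheaf on $\Mf$ defined by this product is the tensor product of the sheaves defined by its factors. Since the global sections functor is symmetric monoidal \cite{MM}, Propositions \ref{prop:cyclic} and \ref{prop:circle} give
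\[\TMF^{\B G}\simeq\TMF\Big[\T^r\times\prod\nolimits_i\Z/n_i\Big]\simeq\TMF[\Hom(\pi_1G,\T)].\qedhere\]
\end{proof}

\end{document}
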